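\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{mathtools,amssymb,amsthm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sym}{Sym}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\title{Instability of Gravitational Instantons with Kaluza--Klein Ends}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}\noindent
We consider the question of whether Ricci-flat metrics of generic holonomy are linearly unstable. We answer it affirmatively for complete manifolds asymptotic to $\mathbb{R}^m\times N$, where $m\geq4$ and $N$ is any closed manifold: the only stable ones are Riemannian products. No symmetry or spin structure is assumed. We also prove that a four-dimensional ALF instanton with a bounded Killing field is stable if and only if it is locally hyperk\"ahler. In particular, the non-Hermitian instantons of Li and Sun are unstable.
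\end{abstract}

\section{Introduction}
A complete Ricci-flat manifold is called \emph{stable} if its Lichnerowicz Laplacian is non-negative on compactly supported symmetric two-tensors. Metrics with a parallel spinor are stable \cite{DWW}, whereas the Riemannian Schwarzschild metric has a negative mode \cite{GPY}. A folklore question, recorded in \cite{BO} and related to a conjecture of Acharya \cite{Ach}, asks whether every Ricci-flat metric of generic holonomy is unstable. The question is of particular interest for manifolds that look at infinity like Euclidean space with a compact fiber. For these, a negative mode is what allows the metric to be read as a decay channel of hot flat space \cite{GPY} or of a Kaluza--Klein vacuum \cite{Wit}.

Thermodynamic arguments predict negative modes for black hole metrics, see \cite{Rea}. To our knowledge, the most general rigorous result for such ends is due to Biquard and Ozuch \cite{BO}. They proved that the Kerr, Taub-bolt and Chen--Teo instantons are unstable, using that these metrics are conformally K\"ahler. The same structure underlies Nilsson's mode stability theorem for instantons of type D \cite{Nil}, its extension to Hermitian instantons \cite{AAD}, and the infinitesimal rigidity theorem of \cite{AA}. Li and Sun \cite{LS} have constructed infinitely many toric asymptotically flat (AF) instantons that are not Hermitian, and none of these arguments applies to them.

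Our two main theorems require no special structure of the curvature. Kaluza--Klein ends are defined in Section \ref{sec:KK}, and asymptotically locally flat (ALF) instantons, which include the AF ones, in Section \ref{sec:ALF}.

\begin{thm}\label{thm:KK}
Let $(M,g)$ be a complete Ricci-flat manifold with a Kaluza--Klein end modeled on $\mathbb{R}^m\times N$, where $m\geq4$. If $g$ is stable, then $(M,g)$ is the Riemannian product of $\mathbb{R}^m$ and a closed manifold.
\end{thm}

\begin{thm}\label{thm:ALF}
An ALF gravitational instanton with a non-zero bounded Killing field is stable if and only if it is locally hyperk\"ahler, i.e., $W^+=0$ or $W^-=0$.
\end{thm}

Theorem \ref{thm:KK} settles the folklore question for these ends, for every fiber and every interior topology. Theorem \ref{thm:ALF} contains the non-compact results of \cite{BO} and also covers the instantons of \cite{LS}.

The strategy resembles that of \cite{Nil}. There, the potential of the radial Teukolsky equation has no evident sign. An auxiliary equation, the angular one, is integrated by parts and added to it, and the total turns out to be minus a sum of non-negative terms. No Teukolsky equation is available on our backgrounds, and we apply a similar procedure to the second variation itself. For Theorem \ref{thm:KK}, the auxiliary equation is the Bochner formula for harmonic coordinates, familiar from the mass formulas of Bartnik \cite{Bar} and Minerbe \cite{Min}. For Theorem \ref{thm:ALF}, we use, as in \cite{Nil}, one scalar equation for each chirality. These are the Riemannian Ernst equations, see \cite{GH,AADNS}. The quadratic form $\mathcal{P}$ below is, in dimension four, that of the conformally covariant operator which is used in \cite{BO} and attributed there to Delay.

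The case $m=3$ without symmetry remains open, as do the ALE and compact cases.

\section{The Stability Operator}
Throughout, $(M,g)$ is a connected, complete, non-compact Ricci-flat manifold of dimension $n\geq4$. We write $\Delta=\nabla^a\nabla_a$, and $h^\circ$ for the trace-free part of a symmetric two-tensor $h$. The Lichnerowicz Laplacian and its quadratic form are\footnote{The sign of the curvature is fixed by $R_{acbd}g^{cd}=\operatorname{Ric}_{ab}$. All norms are tensor norms, also for two-forms.}
\begin{equation}
(\mathbf{L}h)_{ab}=-\Delta h_{ab}-2R_{acbd}h^{cd},\qquad Q(h)=\int_M\langle\mathbf{L}h,h\rangle.
\end{equation}
Thus, $g$ is stable if $Q(h)\geq0$ for all compactly supported $h$. For a one-form $\alpha$, let $D\alpha$ be the trace-free symmetric part of $\nabla\alpha$. Since $g$ is Ricci-flat, we have the standard identities (see \cite[Chapters~1 and~12]{Bes})
\begin{equation}\label{eq:commute}
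\mathbf{L}D\alpha=-D\Delta\alpha,\qquad -\Delta\alpha=\delta d\alpha+d\delta\alpha,\qquad -\dv D\alpha=\tfrac12\delta d\alpha+\tfrac{n-1}{n}d\delta\alpha,
\end{equation}
as well as $\tr\mathbf{L}h=-\Delta\tr h$ and $\dv\mathbf{L}h=-\Delta\dv h$.\footnote{If the curvature tends to zero at infinity, an unstable metric has an $L^2$ eigentensor of $\mathbf{L}$ with negative eigenvalue. By the last two identities, this tensor is transverse and traceless, so it is a negative mode in the usual sense.}

\subsection{The Stability Inequality}
For compactly supported $h$, define
\begin{equation}
\mathcal{P}(h)=Q(h^\circ)-\frac{n}{n-1}\int_M|\dv h^\circ|^2.
\end{equation}

\begin{lem}\label{lem:P}
If $g$ is stable, then $\mathcal{P}(h)\geq0$ for all compactly supported $h$.
\end{lem}
\begin{proof}
We may assume that $h$ is trace-free. Let $\alpha$ be a compactly supported one-form. By \eqref{eq:commute} and the $L^2$ orthogonality of $\delta d\alpha$ and $d\delta\alpha$,
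\begin{equation}
Q(h,D\alpha)=\int_M\langle\dv h,\Delta\alpha\rangle,\qquad
Q(D\alpha)=\tfrac12\|\delta d\alpha\|^2+\tfrac{n-1}{n}\|d\delta\alpha\|^2\leq\tfrac{n-1}{n}\|\Delta\alpha\|^2.
\end{equation}
The Cauchy--Schwarz inequality for the non-negative form $Q$ gives
\begin{equation}
\left(\int_M\langle\dv h,\Delta\alpha\rangle\right)^2\leq\tfrac{n-1}{n}Q(h)\|\Delta\alpha\|^2.
\end{equation}
It remains to see that the forms $\Delta\alpha$ are dense in $L^2$. An $L^2$ one-form orthogonal to all of them is annihilated by $\Delta$, so it is parallel by a cutoff argument. It vanishes because $M$, being complete, non-compact and Ricci-flat, has infinite volume.
\end{proof}

The curvature can be eliminated from $\mathcal{P}$. For a tensor $Z_{abc}$ symmetric in its last two indices, put $\mathsf{d}(Z)_c=Z^a{}_{ac}$, $\mathsf{t}(Z)_a=Z_{ab}{}^b$ and
\begin{equation}\label{eq:p}
\mathsf{p}(Z)=|Z|^2-2Z_{abc}Z^{bac}+|\mathsf{d}(Z)|^2-\frac{1}{n-1}|\mathsf{d}(Z)-\mathsf{t}(Z)|^2.
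\end{equation}

\begin{lem}\label{lem:p}
For compactly supported $h$, we have $\mathcal{P}(h)=\int_M\mathsf{p}(\nabla h)$.
\end{lem}
\begin{proof}
Integrating by parts and commuting derivatives, we find
\begin{equation}
\int_MR_{acbd}h^{ab}h^{cd}=\int_M\left(\nabla_ah_{bc}\nabla^bh^{ac}-|\dv h|^2\right).
\end{equation}
Insert this in $Q(h)$, and use $Q(h^\circ)=Q(h)-\frac1n\|d\tr h\|^2$ and $\dv h^\circ=\dv h-\frac1nd\tr h$.
\end{proof}

\section{Kaluza--Klein Ends}\label{sec:KK}
Let $m\geq4$, let $(N,g_N)$ be a closed connected Riemannian manifold, and let $g_0=|dy|^2+g_N$ be the product metric on $\mathbb{R}^m\times N$. Put $r=|y|$. We say that $(M,g)$ has a \emph{Kaluza--Klein end} modeled on $\mathbb{R}^m\times N$ if the complement of a compact set is identified with $\{r>r_0\}$ in such a way that
\begin{equation}\label{eq:KKdecay}
|g-g_0|+r|\nabla^{g_0}g|=O(r^{-\tau})\qquad\text{for some }\tau>\frac{m-2}{2}.
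\end{equation}
This is the usual range of rates in the positive mass theorem, cf.\ \cite{Dai}. The Schwarzschild metric has $\tau=m-2$. Decreasing $\tau$ if necessary, we assume that $1<\tau<m-1$.

\subsection{The Test Tensors in Harmonic Coordinates}
The indices $i,j,l,p,q,s$ run from $1$ to $m$ and are summed when repeated. For a map $x=(x_1,\dots,x_m):M\to\mathbb{R}^m$, we write
\begin{equation}
H_i=\nabla^2x_i,\qquad G_{ij}=\langle dx_i,dx_j\rangle,\qquad\gamma_{ij}=G_{ij}-\delta_{ij},\qquad E=G_{ii},
\end{equation}
and we set $|H|^2=\langle H_i,H_i\rangle$ and $\rho=1+|x|$.

\begin{lem}\label{lem:coordinates}
There is a harmonic map $x:M\to\mathbb{R}^m$ with $x=y+O(r^{1-\tau})$ on the end. Its differential is bounded, and $H_i$ and $\gamma_{ij}/\rho$ belong to $L^2(M)$.
\end{lem}
\begin{proof}
Extend $y_i$ smoothly to $M$. By \eqref{eq:KKdecay}, $\nabla^2y_i=O(r^{-1-\tau})$, and
\begin{equation}
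\Delta r^{1-\tau}=-(\tau-1)(m-1-\tau)r^{-1-\tau}+O(r^{-1-2\tau})\leq-cr^{-1-\tau}
\end{equation}
for $r\geq r_1$, with $c>0$. Let $b$ equal $r^{1-\tau}$ on $\{r>r_1\}$ and $r_1^{1-\tau}$ on the compact complement $M_1$. Then $b$ is weakly superharmonic. By solving a Dirichlet problem and cutting off, we obtain $w_0\in C_c^\infty(M)$ with $\Delta w_0=-1$ near $M_1$. For large $A$, the function $w=w_0+Ab$ is positive, and a multiple of $-\Delta w$ dominates $|\Delta y_i|$. Now solve $\Delta z=-\Delta y_i$ with zero boundary values on an exhaustion of $M$. By the maximum principle, the solutions are bounded by a fixed multiple of $w$, so a subsequence converges to a solution $z_i=O(r^{1-\tau})$. Put $x_i=y_i+z_i$.

A harmonic function of linear growth on a complete manifold with $\operatorname{Ric}\geq0$ has bounded gradient \cite{CY}, so $dx$ is bounded. The Caccioppoli inequality and the Bochner formula, both localized to an annulus of volume $O(R^m)$, give
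\begin{equation}
\int_{R\leq r\leq2R}\left(R^{-2}|dz_i|^2+|\nabla^2z_i|^2\right)\lesssim\int_{R/4\leq r\leq8R}\left(R^{-4}z_i^2+(\Delta z_i)^2\right)=O(R^{m-2-2\tau}).
\end{equation}
This is summable over dyadic $R$. Since $|H|=O(r^{-1-\tau}+|\nabla^2z|)$ and $|\gamma|=O(r^{-\tau}+|dz|)$, the lemma follows.
\end{proof}

We fix this map $x$. Our auxiliary equation is the Bochner formula
\begin{equation}\label{eq:Bochner}
\Delta\gamma_{ij}=2\langle H_i,H_j\rangle.
\end{equation}
For functions on $\mathbb{R}^m$, let $\Delta_0$ be the Euclidean Laplacian.

\begin{lem}\label{lem:mass}
Let $\Theta\in C_c^\infty(\mathbb{R}^m)$, and let $\Xi$ be the solution of $\Delta_0\Xi=\Theta$ that tends to zero at infinity. Then
\begin{equation}
\lim_{R\to\infty}R^{-2}\int_M\Theta(x/R)\gamma_{ij}=2\,\Xi(0)\int_M\langle H_i,H_j\rangle.
\end{equation}
\end{lem}
\begin{proof}
Let $f=\Xi(x/R)$. Since $x$ is harmonic and $\partial^k\Xi(y)=O(|y|^{2-m-k})$,
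\begin{equation}\label{eq:Deltaf}
\Delta f=R^{-2}(\partial_p\partial_q\Xi)(x/R)G_{pq}=R^{-2}\Theta(x/R)+O\big(|\gamma|(R+|x|)^{-2}\big).
\end{equation}
For fixed $R$, we have $\int_M\gamma_{ij}\Delta f=\int_Mf\Delta\gamma_{ij}$. Indeed, inserting a cutoff function of $x/\ell$ produces an error bounded by a multiple of $\ell^{-m}\int_{\ell\leq|x|\leq2\ell}|\gamma|$, and this is $O(\ell^{1-m/2})$ because $\gamma/\rho\in L^2$. Now use \eqref{eq:Bochner} and \eqref{eq:Deltaf}, and let $R\to\infty$. By dominated convergence, $\int_M|\gamma|^2(R+|x|)^{-2}\to0$ and $\int_Mf\langle H_i,H_j\rangle\to\Xi(0)\int_M\langle H_i,H_j\rangle$.
\end{proof}

Choose a radial function $\psi\in C_c^\infty(\mathbb{R}^m)$ with $\psi(y)=\frac12|y|^2$ for $|y|\leq1$, and denote its partial derivatives by subscripts. The test tensors are
\begin{equation}
h_R=\psi_{ij}(x/R)\,dx_i\otimes dx_j.
\end{equation}
They have compact support because $x$ is proper. Define $C_{abc}=\nabla_ax_i\,(H_i)_{bc}$, and let $\Sym C$ be its total symmetrization. Note that $|C|^2=G_{ij}\langle H_i,H_j\rangle$.

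\begin{lem}\label{lem:U}
As $R\to\infty$, we have $\mathcal{P}(h_R)\to\int_MU$, where
\begin{equation}
U=-(m-2)|H|^2+2|C|^2-6|\Sym C|^2+\frac{n-2}{4(n-1)}|dE|^2.
\end{equation}
\end{lem}
\begin{proof}
With the derivatives of $\psi$ evaluated at $x/R$, we have $\nabla h_R=Y+Z$, where
\begin{equation}\label{eq:YZ}
Y=R^{-1}\psi_{ijl}\,dx_i\otimes dx_j\otimes dx_l,\qquad Z_{abc}=\psi_{ij}\big((H_i)_{ab}\nabla_cx_j+(H_i)_{ac}\nabla_bx_j\big).
\end{equation}
By Lemma \ref{lem:p}, $\mathcal{P}(h_R)$ is the integral of $\mathsf{p}(Z)+2\mathsf{p}(Y,Z)+\mathsf{p}(Y)$.

The tensor $Z$ is bounded by a fixed multiple of $|H|$, and $Z_{abc}=C_{cab}+C_{bac}$ on $\{|x|\leq R\}$. On this set, writing $B=C_{abc}C^{bac}$ and using $\tr H_i=0$, we have
\begin{equation}
|Z|^2=2|C|^2+2B,\qquad Z_{abc}Z^{bac}=|C|^2+3B,\qquad\mathsf{d}(Z)=\tfrac12dE,\qquad\mathsf{t}(Z)=dE.
\end{equation}
Since $3|\Sym C|^2=|C|^2+2B$, dominated convergence gives
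\begin{equation}
\int_M\mathsf{p}(Z)\to\int_M\left(2|C|^2-6|\Sym C|^2+\frac{n-2}{4(n-1)}|dE|^2\right).
\end{equation}

The other two terms are supported in $\{|x|\geq R\}$. In Appendix \ref{sec:cutoff}, we show that
\begin{equation}\label{eq:annulus}
\int_M\big(\mathsf{p}(Y)+2\mathsf{p}(Y,Z)\big)=R^{-2}\int_M\Theta_{ij}(x/R)\gamma_{ij}+o(1),
\end{equation}
where $\Theta_{ij}$ is a smooth, compactly supported, $O(m)$-invariant tensor field on $\mathbb{R}^m$ with trace
\begin{equation}\label{eq:trace}
\Theta_{ii}=\Delta_0\left(\psi_{ij}\psi_{ij}-\tfrac12(\Delta_0\psi)^2\right).
\end{equation}
Let $\Xi_{ij}$ be the decaying solution of $\Delta_0\Xi_{ij}=\Theta_{ij}$. By invariance, $\Xi_{ij}(0)$ is a multiple of $\delta_{ij}$, and by \eqref{eq:trace} its trace is $m-\frac12m^2$. Hence $\Xi_{ij}(0)=-\frac12(m-2)\delta_{ij}$. By Lemma \ref{lem:mass}, the limit of \eqref{eq:annulus} is $-(m-2)\int_M|H|^2$.
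\end{proof}

\subsection{Instability}
The function $U$ contains terms of both signs. We remove the positive ones by means of \eqref{eq:Bochner}.

\begin{proof}[Proof of Theorem \ref{thm:KK}]
By Lemma \ref{lem:coordinates}, $\gamma$ is bounded, $\Delta\gamma\in L^1$, and $\gamma/\rho$ and $d\gamma$ lie in $L^2$. We may therefore multiply \eqref{eq:Bochner} by a component of $\gamma$ and integrate by parts, with no contribution from infinity. Contracting with $\gamma_{ij}$ and with $(E-m)\delta_{ij}$, we see that the functions
\begin{equation}
U_1=2|C|^2-2|H|^2+\sum_{i,j}|dG_{ij}|^2,\qquad U_2=2(E-m)|H|^2+|dE|^2
\end{equation}
have integral zero. Put $G^\circ_{ij}=G_{ij}-\frac Em\delta_{ij}$, so that $\sum|dG_{ij}|^2=\sum|dG_{ij}^\circ|^2+\frac1m|dE|^2$. Then
\begin{equation}\label{eq:squares}
U-U_1-\frac{m-4}{4m}U_2=-\frac{(m-4)(m+E)}{2m}|H|^2-6|\Sym C|^2-\sum_{i,j}|dG^\circ_{ij}|^2-\frac{|dE|^2}{4(n-1)}.
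\end{equation}
Since $m\geq4$ and $E\geq0$, every term on the right is non-positive.

Suppose that $g$ is stable. By Lemmas \ref{lem:P} and \ref{lem:U}, the integral of \eqref{eq:squares} is non-negative, so $dE=0$. The trace of \eqref{eq:Bochner} now gives $H=0$. Thus, the vector fields $\nabla x_i$ are parallel and $\gamma$ is constant. As $\gamma/\rho\in L^2$, we have $\gamma=0$. The flows of the fields $\nabla x_i$ then define an isometry from $\mathbb{R}^m\times x^{-1}(0)$ to $M$, and $x^{-1}(0)$ is compact because $x$ is proper.
\end{proof}

For $m=3$, the first term on the right of \eqref{eq:squares} changes sign. This reflects the existence of the Taub--NUT metric, which is stable, and whose Gibbons--Hawking coordinates have all the properties of $x$ that we used.\footnote{This example also checks the constants. With $V$ the squared length of the circle generator, one has $G_{ij}=V\delta_{ij}$, $|H|^2=3|dV|^2/V$ and $|\Sym C|^2=\frac12|dV|^2$, and the flux of $\nabla V$ through a level set is proportional to $V^2$. The integral of \eqref{eq:squares} is therefore a multiple of $\int_0^1(\frac{3}{2V}-\frac94)V^2\,dV=0$.}

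\section{ALF Instantons}\label{sec:ALF}
Let $\Sigma$ be a closed connected three-manifold with a vector field $\xi$ and a one-form $\eta$ such that $\eta(\xi)=1$ and $\iota_\xi d\eta=0$. Let $\sigma$ be a $\xi$-invariant transverse metric of curvature $1$, and put $g_0=dr^2+r^2\sigma+\eta^2$. An \emph{ALF gravitational instanton} is a complete oriented Ricci-flat four-manifold in which the complement of a compact set is identified with $(r_0,\infty)\times\Sigma$ so that
\begin{equation}
|(\nabla^{g_0})^k(g-g_0)|=O(r^{-\tau-k}),\qquad k=0,1,2,
\end{equation}
for some $\tau\in(\frac12,1]$. This is the definition used in \cite{BO}, with weaker decay. The orbits of $\xi$ need not be closed.

Locally, $g_0$ is a Riemannian submersion over flat $\mathbb{R}^3$ with curvature form $d\eta=O(r^{-2})$. Its curvature tensor is $O(r^{-3})$, and the $g_0$-Hessian of $\frac12r^2$ is $g_0-\eta^2$. Hence, if $\chi$ is a smooth function on $M$ equal to $\frac12r^2$ for large $r$, then
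\begin{equation}\label{eq:ALFdecay}
|\operatorname{Rm}|=O(r^{-2-\tau}),\qquad\nabla\xi=O(r^{-1-\tau}),\qquad\nabla^2\chi=g-\eta^2+O(r^{-\tau}).
\end{equation}
The level sets of $r$ have area $O(r^2)$ and diameter $O(r)$. In particular, a function with $|df|=O(r^{-1-\tau})$ differs from a constant by $O(r^{-\tau})$.

\subsection{The Test Tensor of a Killing Field}
Assume that $g$ is not flat, and let $X$ be a non-zero bounded Killing field, identified with its dual one-form. Put $V=|X|^2$ and $F=dX=2\nabla X$. Since $g$ is Ricci-flat, $\Delta X=0$ and $\Delta V=\frac12|F|^2$, and $F$ is closed and coclosed. Its self-dual and anti-self-dual parts $F^\pm$ are therefore closed.

\begin{lem}\label{lem:X}
After multiplying $X$ by a constant, $X=\xi+O(r^{-\tau})$ and $F=O(r^{-1-\tau})$.
\end{lem}
\begin{proof}
The second derivative of a Killing field is a contraction of the field with the curvature, so $\nabla^2X=O(r^{-2-\tau})$. Taylor's formula along geodesics of length $r/2$ shows that $\nabla X\to0$, and integrating inward from infinity gives $\nabla X=O(r^{-1-\tau})$. Consequently, there are constants $c$ and $v$ with $\langle X,\xi\rangle=c+O(r^{-\tau})$ and $|X-c\xi|=v+O(r^{-\tau})$. By \eqref{eq:ALFdecay},
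\begin{equation}
XX\chi=\nabla^2\chi(X,X)+d\chi(\nabla_XX)=v^2+O(r^{-\tau}).
\end{equation}
If $v>0$, every orbit of $X$ starting at large $r$ escapes to infinity in one time direction. As $|\operatorname{Rm}|$ is constant along orbits, $g$ is then flat on an open set, and hence everywhere, since Einstein metrics are analytic. Thus $v=0$. Finally, $c\neq0$ by the maximum principle, because $V$ is subharmonic and tends to $c^2$.
\end{proof}

\begin{lem}\label{lem:Ernst}
There are functions $u_\pm=O(r^{-\tau})$ on $M$ with $du_\pm=2\iota_XF^\pm$. They satisfy
\begin{equation}\label{eq:Ernst}
\Delta u_\pm=-|F^\pm|^2,\qquad|du_\pm|^2=V|F^\pm|^2,\qquad du_++du_-=-2\,dV.
\end{equation}
\end{lem}
\begin{proof}
The one-forms $\iota_XF^\pm$ are closed, because $F^\pm$ is closed and $X$-invariant. A loop in $\Sigma$ has length $O(r)$ at radius $r$, so their periods on the end vanish by Lemma \ref{lem:X}. Suppose that one of them has a non-zero period on $M$. The kernel of its period homomorphism then defines a covering with infinitely many sheets, which is trivial over the end. This covering has infinitely many ends, whereas a complete manifold with $\operatorname{Ric}\geq0$ has at most two \cite{CG}. Hence both forms are exact, and we normalize the primitives to vanish at infinity.

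Since $F^\pm$ is coclosed, $\Delta u_\pm=2(\nabla^bX^a)F^\pm_{ab}=-|F^\pm|^2$. The other two identities follow from $F^\pm_{ac}F^{\pm}_b{}^c=\frac14|F^\pm|^2g_{ab}$ and $\iota_XF=-dV$.
\end{proof}

Let $S_{ab}=F_{ac}F_b{}^c$. The Maxwell stress tensor $S^\circ$ is divergence-free and is $O(r^{-2-2\tau})$, so it is integrable. On trace-free tensors, $\mathcal{P}$ is the quadratic form of the operator $\mathbf{P}=\mathbf{L}+\frac43D\dv$. The next identity can be viewed as a linearized form of Harrison's transformation \cite{Har}.

\begin{lem}\label{lem:h}
The tensor $h=(X\otimes X+\nabla^2\chi)^\circ$ satisfies $h=O(r^{-\tau})$ and $\mathbf{P}h=-S^\circ$.
\end{lem}
\begin{proof}
The decay follows from \eqref{eq:ALFdecay} and Lemma \ref{lem:X}. By \eqref{eq:commute}, $\mathbf{L}Dd\chi=-Dd\Delta\chi$ and $\dv Dd\chi=\frac34d\Delta\chi$, so $\mathbf{P}$ annihilates $(\nabla^2\chi)^\circ=Dd\chi$. For the Killing field, we have
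\begin{equation}
\Delta(X\otimes X)=\tfrac12S,\qquad\nabla_a\nabla_bV=\tfrac12S_{ab}-2R_{acbd}X^cX^d,
\end{equation}
and hence $\mathbf{L}(X\otimes X)=-S+\nabla^2V$. Moreover, $\nabla_XX=-\frac12dV$ gives $\dv(X\otimes X)^\circ=-\frac34dV$. The Hessians of $V$ cancel in $\mathbf{P}(X\otimes X)^\circ$, which leaves $-S^\circ$.
\end{proof}

\subsection{Instability}
\begin{proof}[Proof of Theorem \ref{thm:ALF}]
Suppose first that $W^+=0$. Then $\Lambda^+$ is flat, and on trace-free tensors, viewed as sections of $\Lambda^-\otimes\Lambda^+$, the operator $\mathbf{L}$ is the Hodge Laplacian with coefficients in $\Lambda^+$, see \cite[Section~1]{BO}. On multiples of $g$, it is $-\Delta$. Thus $g$ is stable, and the same holds if $W^-=0$.

Now suppose that neither $W^+$ nor $W^-$ vanishes identically. Up to a non-zero constant, $\nabla_YF^\pm$ equals $W^\pm(X\wedge Y)$. Where $X\neq0$, the forms $(X\wedge Y)^\pm$ span $\Lambda^\pm$, and such points are dense. Hence neither $F^+$ nor $F^-$ vanishes identically. By \eqref{eq:Ernst} and the strong maximum principle, $u_+>0$ on $M$.

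Let $h$ be as in Lemma \ref{lem:h}, and let $\zeta_R$ be a cutoff function that falls from $1$ to $0$ between $r=R$ and $r=2R$, with $|d\zeta_R|=O(R^{-1})$. Integration by parts gives
\begin{equation}
\mathcal{P}(\zeta_Rh)=\int_M\zeta_R^2\langle\mathbf{P}h,h\rangle+\int_M\left(|d\zeta_R|^2|h|^2-\tfrac43|h(\nabla\zeta_R,\cdot)|^2\right).
\end{equation}
The last integral is $O(R^{1-2\tau})$ and tends to zero. Furthermore, $\int_M\langle S^\circ,\nabla^2\chi\rangle=0$, since $S^\circ$ is divergence-free and the flux of $S^\circ(\nabla\chi,\cdot)$ through $\{r=R\}$ is $O(R^{1-2\tau})$. Finally, \eqref{eq:Ernst} gives
\begin{equation}
S^\circ(X,X)=|dV|^2-\tfrac14V|F|^2=\tfrac12\langle du_+,du_-\rangle.
\end{equation}
Integrating by parts once more, again with a boundary term $O(R^{1-2\tau})$, we obtain
\begin{equation}
\lim_{R\to\infty}\mathcal{P}(\zeta_Rh)=-\frac12\int_M\langle du_+,du_-\rangle=-\frac12\int_Mu_+|F^-|^2<0.
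\end{equation}
By Lemma \ref{lem:P}, $g$ is unstable.
\end{proof}

\appendix
\section{The Cutoff Terms}\label{sec:cutoff}
We prove \eqref{eq:annulus} and \eqref{eq:trace}. Put $\phi=\Delta_0\psi$ and $v_i=\nabla x_i$. Functions on $\mathbb{R}^m$ are evaluated at $x/R$. We write $f_1\simeq f_2$ if the integrals of $f_1$ and $f_2$ differ by at most a fixed multiple of
\begin{equation}
\int_{|x|\geq R}\left(|H|^2+\rho^{-2}|\gamma|^2\right),
\end{equation}
which tends to zero by Lemma \ref{lem:coordinates}. On the support of $Y$, the function $\rho$ is comparable to $R$. We may therefore discard terms of size $R^{-2}|\gamma|^2$ or $R^{-1}|\gamma||H|$ there.

Since $Y$ is totally symmetric, \eqref{eq:p} gives
\begin{equation}
\mathsf{p}(Y)=|\mathsf{d}(Y)|^2-|Y|^2,\qquad\mathsf{p}(Y,Z)=\langle\mathsf{d}(Y),\mathsf{d}(Z)\rangle-\langle Y,Z\rangle.
\end{equation}

\subsection{The Term $\mathsf{p}(Y)$}
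Expanding $G_{ij}=\delta_{ij}+\gamma_{ij}$, we get
\begin{align}
\mathsf{p}(Y)&=R^{-2}\psi_{ijl}\psi_{pqs}(G_{ij}G_{pq}-G_{ip}G_{jq})G_{ls}\\
&\simeq R^{-2}\big(\phi_l\phi_l-\psi_{ijl}\psi_{ijl}\big)+R^{-2}\big(\phi_i\phi_j+2\phi_l\psi_{ijl}-3\psi_{ipq}\psi_{jpq}\big)\gamma_{ij}.
\end{align}
The first bracket equals $\partial_iJ_i$, where $J_i=\psi_{il}\phi_l-\psi_{pq}\psi_{ipq}$. Since $\dv v_i=0$, the compactly supported vector field $J_iv_i$ has divergence $R^{-1}(\partial_jJ_i)G_{ij}$. Therefore,
\begin{equation}
\int_M\partial_iJ_i=-\int_M(\partial_jJ_i)\gamma_{ij}.
\end{equation}

\subsection{The Mixed Term}
Differentiating the definition of $G$, and using \eqref{eq:YZ}, we have
\begin{equation}
2H_i(v_p,v_q)=v_p\gamma_{iq}+v_q\gamma_{ip}-v_i\gamma_{pq},\qquad\mathsf{d}(Z)=\tfrac12\psi_{ij}\,d\gamma_{ij}.
\end{equation}
Since $\langle Y,Z\rangle=2R^{-1}\psi_{pql}\psi_{ij}G_{jl}H_i(v_p,v_q)$, it follows that
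\begin{align}
2\mathsf{p}(Y,Z)&\simeq R^{-1}\big(\phi_p\psi_{ij}-4\psi_{il}\psi_{jlp}+2\psi_{pl}\psi_{ijl}\big)v_p\gamma_{ij}\\
&\simeq R^{-2}\partial_p\big(4\psi_{il}\psi_{jlp}-2\psi_{pl}\psi_{ijl}-\phi_p\psi_{ij}\big)\gamma_{ij},
\end{align}
where the second step is an integration by parts along the divergence-free field $v_p$.

\subsection{The Sum}
We have shown that \eqref{eq:annulus} holds with
\begin{equation}
\Theta_{ij}=\phi_i\phi_j+2\phi_l\psi_{ijl}-3\psi_{ipq}\psi_{jpq}-\partial_jJ_i+\partial_p\big(4\psi_{il}\psi_{jlp}-2\psi_{pl}\psi_{ijl}-\phi_p\psi_{ij}\big).
\end{equation}
This tensor field is compactly supported, and it is $O(m)$-invariant because $\psi$ is radial. Its first three terms have trace $3\partial_pJ_p$. Hence
\begin{equation}
\Theta_{ii}=\partial_p\big(2J_p+4\psi_{il}\psi_{ilp}-2\psi_{pl}\phi_l-\phi\phi_p\big)=\partial_p\big(2\psi_{il}\psi_{ilp}-\phi\phi_p\big),
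\end{equation}
which is \eqref{eq:trace}.

\end{document}
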